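\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}

\numberwithin{equation}{section}
\renewcommand\thesubsection{\thesection.\Alph{subsection}}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{conj}[equation]{Conjecture}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\theoremstyle{remark}
\newtheorem{rema}[equation]{Remark}
\newtheorem{exemple}[equation]{Example}

\newcommand{\CM}{\mathbb{C}}
\newcommand{\ZM}{\mathbb{Z}}
\newcommand{\Gb}{\mathbf{G}}
\newcommand{\Hb}{\mathbf{H}}
\newcommand{\Lb}{\mathbf{L}}
\newcommand{\Mb}{\mathbf{M}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\Tb}{\mathbf{T}}
\newcommand{\Zb}{\mathbf{Z}}
\newcommand{\AC}{\mathcal{A}}
\newcommand{\BC}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\LC}{\mathcal{L}}
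\newcommand{\OC}{\mathcal{O}}
\newcommand{\SC}{\mathcal{S}}
\newcommand{\VC}{\mathcal{V}}
\newcommand{\ZC}{\mathcal{Z}}
\newcommand{\eu}{\mathbf{eu}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\finl}{~$\blacksquare$}
\DeclareMathOperator{\CF}{CF}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Un}{Un}
\newcommand{\hyp}[1]{\begin{center}\fbox{\begin{minipage}{0.85\textwidth}
\textbf{Hypothesis and notation.} \itshape #1\end{minipage}}\end{center}\medskip}

\begin{document}

\title{On unipotent blocks and Calogero--Moser spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach to every $d$-Harish-Chandra series of unipotent characters of a finite reductive group a symplectic leaf in a fixed point subvariety of the Calogero--Moser space of its Weyl group. We prove that the normalized closure of this leaf is the Calogero--Moser space of the relative Weyl group, with the parameters of the cyclotomic Hecke algebra of the series. This was conjectured by Bonnaf\'e.
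\end{abstract}

\maketitle

\section{Notation and main results}

\subsection{Reflection cosets}
Let $W$ be a finite group generated by reflections of a finite dimensional complex vector space $V$. Let $\AC$ be the set of reflecting hyperplanes and $V_\reg$ the complement of their union. For $H\in\AC$, let $\alpha_H\in V^*$ be an equation of $H$, and let $W_H$ be the pointwise stabilizer of $H$, which is cyclic of some order $m_H$. A \emph{parameter} is a $W$-invariant family of complex numbers $k=(k_{H,j})$, where $H\in\AC$ and $j\in\ZM/m_H\ZM$. Only the differences $k_{H,i}-k_{H,j}$ matter for the Cherednik algebra, so we require $\sum_jk_{H,j}=0$. Put
$$\eta_H=\sum_j k_{H,j}\sum_{w\in W_H}\det(w)^jw,\qquad \eta_W=\sum_{H\in\AC}\eta_H\in\mathrm{Z}(\CM W).$$
Thus $\eta_H$ is a linear combination of reflections, with eigenvalues $m_Hk_{H,j}$. Parabolic subgroups always carry the restriction of $k$.

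Let $\tau\in\mathrm{GL}(V)$ be an element of finite order which normalizes $W$ and preserves $k$. We write $\CF(W\tau)$ for the space of functions on $W\tau$ that are invariant under conjugation by $W$. Choosing an extension $\tilde\chi$ to $W\rtimes\la\tau\ra$ of each $\tau$-stable $\chi\in\Irr(W)$ gives a basis of $\CF(W\tau)$. The algebra $\mathrm{Z}(\CM W)$ acts by $(cf)(g)=f(cg)$, and its primitive idempotent $e_\chi$ projects onto $\CM\tilde\chi$. We call $f\in\CF(W\tau)$ \emph{elliptic} if $f(g)=0$ whenever $V^g\neq0$.

A subgroup $P$ of $W$ is \emph{$\tau$-split} if it is the pointwise stabilizer of a subspace of $V^\tau$. For such a subgroup we put
$$V'=V^P\cap V^\tau,\qquad V'_\circ=\{b\in V'\mid W_b=P\},\qquad N=\mathrm{N}_W(V')/P,$$
and we let $V''$ be the complement of $V'$ that is stable under $P$ and $\tau$. Ellipticity of a function on $P\tau$ always refers to the action on $V''$.

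\subsection{Rational Cherednik algebra and Calogero--Moser space}
Regard $y\in V$ as the function $(v,\xi)\mapsto\la y,\xi\ra$ on $V_\reg\times V^*$. The rational Cherednik algebra $\Hb=\Hb_k(V,W)$ is the subalgebra of $\CM[V_\reg\times V^*]\rtimes W$ generated by $\CM[V]$, $W$ and the Dunkl elements
$$D_y=y-\sum_{H\in\AC}\frac{\la y,\alpha_H\ra}{\alpha_H}\,\eta_H\qquad(y\in V).$$
We use the following facts from \cite{EG,Go,BR}. The $D_y$ generate a polynomial algebra $\CM[D]\simeq\CM[V^*]$, and there is a PBW decomposition $\Hb=\CM[V]\otimes\CM W\otimes\CM[D]$. The center $\Zb$ of $\Hb$ is a normal domain, free of finite rank over $\Pb=\CM[V]^W\otimes\CM[D]^W$. Its spectrum $\ZC=\ZC_k(V,W)$ is the \emph{Calogero--Moser space}, and we write
$$\Upsilon=(\Upsilon_+,\Upsilon_-):\ZC\longrightarrow V/W\times V^*/W$$
for the resulting finite flat morphism. The part of $\ZC$ above $V_\reg/W$ is $(V_\reg\times V^*)/W$, and its usual Poisson bracket extends to $\ZC$. The function $\la v,\xi\ra$ is the \emph{Euler element} $\eu=\sum_ix_iD_{y_i}+\eta_W\in\Zb$, where $(x_i)$ and $(y_i)$ are dual bases.

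\subsection{Fixed points and leaves}
The grading with $\deg V^*=1$, $\deg W=0$ and $\deg D_y=-1$ gives an action of $\CM^\times$ on $\ZC$, whose fixed point set is the finite set $\Upsilon^{-1}(0)$. For a $W$-module $E$, let $\Delta(E)=\Hb\otimes_{\CM[D]\rtimes W}E$ be the Verma module, the $D_y$ acting on $E$ by zero. There is a surjection $\Irr(W)\to\ZC^{\CM^\times}$, $\chi\mapsto z_\chi$, such that each $u\in\Zb$ of degree $0$ acts on $\Delta(\chi)$ by the scalar $u(z_\chi)$. For $p\in\ZC^{\CM^\times}$ and such a $u$, put
$$e_p=\sum_{z_\chi=p}e_\chi,\qquad \Omega(u)=\sum_{p}u(p)\,e_p.$$
Then $\Omega(\eu)=\eta_W$. We choose $u^p\in\Zb$ of degree $0$ with $\Omega(u^p)=e_p$. The closure of each $\CM^\times$-orbit in $\Upsilon_-^{-1}(0)$ contains a fixed point, so $u^p$ takes only the values $0$ and $1$ on $\Upsilon_-^{-1}(0)$.

The reduced fixed point variety $\ZC^\tau$ depends only on $W\tau$. The bracket of $\tau$-invariant functions makes it a Poisson variety with finitely many symplectic leaves \cite{Bo1}. A point of $\ZC^\tau$ is \emph{$\tau$-cuspidal} if it is a leaf. A $\tau$-split subgroup $P$ and a $\tau$-cuspidal point $z$ of $\ZC(V'',P)$ determine a leaf $\SC_{P,z}$ of $\ZC^\tau$, of dimension $2\dim V'$. We recall its construction in Section~\ref{sec:loc}.

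\subsection{Unipotent characters}\label{sub:unip}
Let $\Gb$ be a connected reductive group defined over $\mathbb{F}_q$, with Frobenius endomorphism $F$. Fix $d\geq1$ and a primitive $d$-th root of unity $\zeta$. Let $(\Lb,\lambda)$ be a \emph{$d$-cuspidal pair}. This means that $\Lb$ is a $d$-split Levi subgroup and that $\lambda$ is a unipotent character of $\Lb^F$ whose Lusztig restriction to every proper $d$-split Levi subgroup of $\Lb$ is zero.

Choose an $F$-stable maximal torus $\Tb$ of $\Lb$. Let $V$ be its complexified cocharacter lattice, and let $W$ and $P$ be the Weyl groups of $\Gb$ and $\Lb$. Write $F=q\varphi$ on $V$ and put $\tau=\zeta\varphi$. We take equal parameters $k_{H,0}-k_{H,1}=1$, so that $\eta_W$ is the sum of all reflections. When $\Gb$ is split, $\ZC^\tau=\ZC^{\mu_d}$.

The $d$-split Levi subgroups $\Mb\supset\Lb$ correspond, through their Weyl groups, to the $\tau$-split subgroups $M\supset P$. We have $N=\mathrm{N}_{\Gb^F}(\Lb)/\Lb^F$. Put $W'_M=\mathrm{N}_{\Mb^F}(\Lb,\lambda)/\Lb^F$ and $W'=W'_W$. The set $\Un(\Mb,\lambda)$ of constituents of $R_\Lb^\Mb\lambda$ is a \emph{$d$-Harish-Chandra series}. The basic result on these series is the following one \cite[Theorem~3.2]{BMM}; see also \cite[\S4.6]{GeMa}.

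\begin{theo}[Brou\'e--Malle--Michel]\label{theo:bmm}
\leavevmode
\begin{itemize}
\item[(a)] The series $\Un(\Gb,\lambda)$, for $(\Lb,\lambda)$ up to $\Gb^F$-conjugacy, partition the set of unipotent characters of $\Gb^F$.
\item[(b)] The group $W'$ acts on $V'$ as a reflection group. There are bijective isometries $I_\Mb:\ZM\Irr(W'_M)\to\ZM\Un(\Mb,\lambda)$, written $\phi\mapsto\pm\rho_\phi$, which are compatible with conjugation and satisfy $I_\Lb(1)=\lambda$ and $R_\Mb^\Gb\circ I_\Mb=I_\Gb\circ\Ind_{W'_M}^{W'}$.
\end{itemize}
\end{theo}

If $\ell$ is a large prime and $q$ has order $d$ modulo $\ell$, the series are the sets of unipotent characters of the unipotent $\ell$-blocks \cite[\S5]{BMM}.

For a unipotent character $\rho$ of $\Mb^F$, let $a_\rho$ and $A_\rho$ be the valuation and the degree of its degree polynomial, and put
$$\kappa(\rho)=\#\{\text{reflections of }M\}-a_\rho-A_\rho.$$
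Let $\AC'$ be the set of hyperplanes of $V'$ cut out by members of $\AC$. It contains the reflecting hyperplanes of $W'$. For $H\in\AC'$, let $M_H$ be the pointwise stabilizer of $H$ in $W$. Then $W'_{M_H}$ is the cyclic group $W'_H$. We define a parameter $k_\lambda$ for $(V',W')$ by prescribing the associated elements of $\CM W'_H$:
\begin{equation}\label{eq:param}
\eta'_H=\sum_{\phi\in\Irr(W'_H)}\bigl(\kappa(\rho_\phi)-\kappa(\lambda)\bigr)\,e_\phi .
\end{equation}
Lemma~\ref{lem:rank1} will show that these coefficients have sum zero.

\begin{rema}
The parameters $u_{H,j}$ of the cyclotomic Hecke algebra of the series \cite{BrMa}, \cite[\S4.6]{GeMa} are roots of unity times powers $q^{k_{H,j}}$. They are such that the degrees of the characters in $\Un(\Mb_H,\lambda)$ are $\pm R_\Lb^{\Mb_H}\lambda(1)\prod_{i\neq j}(1-u_{H,j}/u_{H,i})^{-1}$. The valuation and the degree of this expression add up to $-m_Hk_{H,j}$ plus a term independent of $j$. So $k_\lambda$ is the normalized family of exponents of that Hecke algebra. Conventions for numbering the $k_{H,j}$ vary, but our proof of Theorem~A(a)--(c) works for every numbering.\finl
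\end{rema}

We shall check in Proposition~\ref{prop:fam} that $z_\chi$ depends only on the Lusztig family of $\chi$. Each unipotent character $\rho$ therefore defines a $\CM^\times$-fixed point $z_\rho$, namely the one attached to its family.

\subsection{Main results}
Call the isometries $I_\Mb$ \emph{transitive} if $R_\Mb^{\Mb'}\circ I_\Mb=I_{\Mb'}\circ\Ind$ for all $\Mb\subset\Mb'$.

\begin{theoA}
Let $(\Lb,\lambda)$ be a $d$-cuspidal pair of $\Gb$. Then:
\begin{itemize}
\item[(a)] The point $z_\lambda$ of $\ZC(V'',P)$ is $\tau$-cuspidal, and its stabilizer in $N$ is $W'$.
\item[(b)] There is a $\CM^\times$-equivariant Poisson morphism
$$\psi:\ZC_{k_\lambda}(V',W')\longrightarrow\ZC^\tau$$
which identifies its source with the normalization of the closure of the leaf $\SC_{P,z_\lambda}$.
\item[(c)] For every $p\in\ZC^{\CM^\times}$,
$$\sum_{\substack{\rho\in\Un(\Gb,\lambda)\\ z_\rho=p}}\la R_\Lb^\Gb\lambda,\rho\ra^2=\sum_{\substack{\phi\in\Irr(W')\\ \psi(z_\phi)=p}}\phi(1)^2 .$$
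In particular, the $\CM^\times$-fixed points in the closure of the leaf are exactly the points $z_\rho$ with $\rho\in\Un(\Gb,\lambda)$.
\item[(d)] If the isometries are transitive, then $\psi(z_\phi)=z_{\rho_\phi}$ for all $\phi\in\Irr(W')$.
\end{itemize}
\end{theoA}

Statements (a), (b) and (c) are unconditional. The hypothesis of (d) holds for the usual labelling when $d=1$ \cite{HL}. It follows from Theorem~\ref{theo:bmm} when $\dim V'\leq2$, because induction from $W'_H$ to $W'$ is injective. We have not verified it in the other cases.

\begin{exemple}
Take $\Gb$ of type $E_8$, $d=4$ and $\Lb$ a torus. Then $W'=G_{31}$ and each $M_H$ has type $A_1\times A_1$. So the leaf of dimension $8$ in $\ZC^{\mu_4}$ has as normalized closure the Calogero--Moser space of $G_{31}$ with $k_{H,0}-k_{H,1}=2$.\finl
\end{exemple}

The link between the two sides of Theorem~A is the function on $W\tau$ that records the multiplicities of a unipotent character in the Deligne--Lusztig characters. The next result explains how class functions detect leaves. It holds for all complex reflection groups, all parameters and all $\tau$.

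\begin{theoB}
Let $P$ be $\tau$-split, let $f\in\CF(P\tau)$ be an elliptic eigenvector of $\eta_P$, and let $z$ be a $\CM^\times$-fixed point of $\ZC(V'',P)$. Then:
\begin{itemize}
\item[(a)] The function $e_zf$ is elliptic. If it is nonzero, then $z$ is $\tau$-cuspidal.
\item[(b)] Assume that $f=e_zf$ and $\Ind_{P\tau}^{W\tau}f\neq0$. A point $p\in\ZC^{\CM^\times}$ lies in the closure of $\SC_{P,z}$ if and only if $e_p\Ind_{P\tau}^{W\tau}f\neq0$.
\end{itemize}
\end{theoB}

\subsection{Conjectures}
Bonnaf\'e and Shan \cite{BS} computed the equivariant cohomology of a smooth Calogero--Moser space by restricting induced Koszul classes to the $\CM^\times$-fixed points. In the survey \cite{Bo3}, Bonnaf\'e explains that the main motivation for this and several related papers was to understand the analogies between $\ZC$ and unipotent representations. The main conjecture of that survey, as formulated in its introduction, is the following.

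\begin{conj}[Bonnaf\'e]\label{conj:main}
Each $d$-Harish-Chandra series corresponds to a symplectic leaf of $\ZC^\tau$ whose normalized closure is a Calogero--Moser space. The group of this space contains $W'$, and its parameter restricts to that of the cyclotomic Hecke algebra of the series.
\end{conj}

Theorem~A(a)--(b) proves it, with the group equal to $W'$. The cases treated in \cite{Bo3} are type $A$ (using \cite{BoMa}), the classical types with $d=1$, and types $B_2$ and $G_2$ with $d$ the Coxeter number. For $G(l,1,n)$, leaf closures were identified with Calogero--Moser spaces by quiver methods in \cite{BoMa,Mak}. When the source of $\psi$ is smooth, \cite[Theorem~A]{BS} now describes the equivariant cohomology of the normalized leaf closure: it is the Rees algebra of $\mathrm{Z}(\CM W')$, and its rank is the number of characters in the series.

Suppose next that $\tau$ fixes a vector of $V_\reg$. For $P=1$, Theorem~B(b) says that $p$ lies in the component of $\ZC^\tau$ of maximal dimension if and only if $\tilde\chi(\tau)\neq0$ for some $\tau$-stable $\chi$ with $z_\chi=p$. The ``if'' part is proved in \cite{Bo2}, where the converse is conjectured.

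Proposition~\ref{prop:fam} is one inclusion in the conjecture of Gordon and Martino \cite{GoMa} for Weyl groups with equal parameters. We need the other inclusion only in types $A$ and $D$, where it is known. We do not claim that every leaf comes from a series, and we do not treat the Suzuki and Ree groups.

\subsection{Structure of the paper}
Section~\ref{sec:loc} recalls the local structure of $\ZC$. In Section~\ref{sec:ell} we show that elliptic eigenvectors of $\eta_W$ come from finite dimensional $\Hb$-modules. Section~\ref{sec:lef} contains a Lefschetz formula along leaves, which plays on a singular space the role of the computation in \cite[\S4]{BS}, and the proof of Theorem~B. Section~\ref{sec:gaudin} deals with Gaudin elements. Theorem~A is proved in Section~\ref{sec:A}.

\section{Parabolic localization and leaves}\label{sec:loc}

\subsection{\'Etale charts}
Let $M$ be a parabolic subgroup of $W$, let $\AC_M$ be its set of reflecting hyperplanes, and let $U$ be the complement in $V$ of the other members of $\AC$. The following is the \'etale form of an isomorphism of Bezrukavnikov and Etingof \cite[Theorem~3.2]{BE}; see \cite{Be1} for the present setting.

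\begin{prop}\label{prop:be}
\leavevmode
\begin{itemize}
\item[(a)] The identity of $V_\reg\times V^*$ induces an isomorphism from the part of $\ZC(V,M)$ above $U/M$ onto $U/M\times_{V/W}\ZC$. It therefore gives an \'etale Poisson morphism $j_M$ from this part to $\ZC$.
\item[(b)] The functor $X\mapsto\CM W\otimes_{\CM M}X$ is a Morita equivalence, compatible with {\rm(a)}, between the pullbacks of $\Hb(V,M)$ and $\Hb$ to $U/M$. On $1\otimes X$, the algebra $\CM[V]$ acts as on $X$, and
\begin{equation}\label{eq:be}
D_y(1\otimes m)=1\otimes D^M_ym-\sum_{H\notin\AC_M}\frac{\la y,\alpha_H\ra}{\alpha_H}\,\eta_H(1\otimes m).
\end{equation}
\end{itemize}
\end{prop}

\begin{proof}
The pullback of $\Hb$ contains the functions on $U/M\times_{V/W}V=W\times_MU$. Let $\iota$ be the idempotent of the component $U$. Its conjugates under $W$ are orthogonal with sum $1$, so truncation by $\iota$ is a Morita equivalence. We have $\iota s\iota=0$ for every reflection $s\notin M$, hence $\iota D_y\iota=D_y^M\iota$. So the truncated algebra contains the pullback of $\Hb(V,M)$, and the PBW decompositions show that they are equal. This gives (b), and (a) follows by taking centers.
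\end{proof}

The presentation of $\Hb$ by generators and relations is symmetric in $V$ and $V^*$. So there is a similar equivalence with the roles of $\CM[V]$ and $\CM[D]$ exchanged.

\subsection{Leaves}
Let $P$ be $\tau$-split and let $z$ be a $\tau$-cuspidal point of $\ZC(V'',P)$. It is fixed by $\CM^\times$. We have $\ZC(V,P)=V'\times V'^*\times\ZC(V'',P)$. Define
\begin{equation}\label{eq:psi}
\psi:V'_\circ\times V'^*\longrightarrow\ZC^\tau,\qquad \psi(b,\xi)=j_P(b,\xi,z).
\end{equation}
This map is $\CM^\times$-equivariant, $\Upsilon_+\psi(b,\xi)$ is the class of $b$, and $\psi^*\eu=\la b,\xi\ra+\eu(z)$. Since $j_P$ is \'etale, Poisson and $\tau$-equivariant, $\psi$ is an \'etale Poisson map onto an open subset of a leaf of $\ZC^\tau$. This leaf is $\SC_{P,z}$; compare \cite{Be1,Lo,Bo1}.

\begin{lem}\label{lem:fibers}
If $b$ and $wb$ lie in $V'_\circ$, where $w\in W$, then $w$ stabilizes $V'$. The same holds in $V'^*$. The fibers of $\psi$ are the orbits of the stabilizer $N_z$ of $z$ in $N$.
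\end{lem}

\begin{proof}
The element $w$ normalizes $P$, and $\tau^{-1}w^{-1}\tau w\in W_b=P$. So $w$ normalizes the coset $P\tau$, whose space of common fixed vectors is $V'$. The last assertion follows because $j_P$ is invariant under $\mathrm{N}_W(P)$ and is injective above each point of $U/P$.
\end{proof}

In particular, $V'/N$ and $V'^*/N$ are the normalizations of their images in $V/W$ and $V^*/W$.

\section{Elliptic class functions and twisted traces}\label{sec:ell}

\subsection{Koszul cohomology}
For an $\Hb$-module $X$, put $K^\bullet(X)=\Ext^\bullet_{\CM[D]}(\CM,X)$. This is the cohomology of the Koszul complex $\wedge^\bullet V^*\otimes X$. By the PBW decomposition, $\Hom_W(E,K^\bullet(X))=\Ext^\bullet_\Hb(\Delta(E),X)$. A central element acts in the same way through the two arguments of $\Ext_\Hb$, so
\begin{equation}\label{eq:central}
\text{\it each $u\in\Zb$ of degree $0$ acts on $K^\bullet(X)$ as $\Omega(u)$.}
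\end{equation}

Let $\LC(\chi)$ be the graded simple quotient of $\Delta(\chi)$. These modules are finite dimensional, simple and pairwise non-isomorphic as ungraded modules, and $\Zb$ acts on $\LC(\chi)$ through the point $z_\chi$ \cite{Go}. If $\chi$ is $\tau$-stable, the choice of $\tilde\chi$ makes $\tau$ act on $\Delta(\chi)$ and on $\LC=\LC(\chi)$. Put
$$f_\LC(g)=\det(1-g,V^*)\Tr(g,\LC)=\sum_i(-1)^i\Tr(g,K^i(\LC))\qquad(g\in W\tau).$$
This function is elliptic, and $f_\LC=e_{z_\chi}f_\LC$ by \eqref{eq:central}.

\begin{prop}\label{prop:cusp}
If $f_{\LC(\chi)}\neq0$, then $z_\chi$ is $\tau$-cuspidal.
\end{prop}

\begin{proof}
Choose $g=w\tau$ with $V^g=0$ and $\Tr(g,\LC(\chi))\neq0$. Let $C\subset\Hb$ be the span of the elements $aa'-a'\tau(a)$. Let $A$ be the algebra of $\tau$-invariants in $\Zb$, and consider its ideal $J=\{u\in A\mid uw\in C\}$.

For $x\in V^*$ and $a\in\CM[V]$ we have $(x-g(x))aw=x\cdot aw-aw\,\tau(x)\in C$. As $1-g$ is invertible, $aw\in C$ for every $a\in\CM[V]$ without constant term. The same holds for $\CM[D]$. So $J$ has finite codimension in $A$.

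Let $u\in A$. Lift it to an element $\tilde u$, invariant under $W$ and $\tau$, of the usual deformation of $\Hb$ over $\CM[\hbar]$ (recalled in the next proof). Then $\hbar^{-1}[\tilde u,-]$ reduces to a derivation of $\Hb$ that extends $\{u,-\}$, kills $W$ and commutes with $\tau$. It preserves $C$, so $J$ is a Poisson ideal.

Finally $\Tr(c\tau,\LC(\chi))=0$ for $c\in C$, so $J$ vanishes at $z_\chi$. The maximal ideal of $z_\chi$ in $A$ is thus a minimal prime over a Poisson ideal, and is therefore Poisson.
\end{proof}

\subsection{A spanning theorem}
The next proof uses the twisted traces defined by Verma modules and the differential equation that they satisfy; compare \cite{ES,KMP}.

\begin{theo}\label{theo:span}
Every elliptic eigenvector of $\eta_W$ in $\CF(W\tau)$ is a linear combination of the functions $f_{\LC(\chi)}$.
\end{theo}

\begin{proof}
Write the eigenvector as $f=\sum_\chi f_\chi\tilde\chi$, with $\eta_Wf=\kappa f$. We deform $\Hb$ over $\CM[\hbar,\epsilon]$, writing $y$ in place of $D_y$. The commutator $[y,x]$ becomes $\hbar\la y,x\ra$ plus $\epsilon$ times its value in $\Hb$. The PBW decomposition and the Verma modules deform \cite{EG}. The element $\eu=\sum_ix_iy_i+\epsilon\eta_W$ acts on the component $\Delta(\chi)_m$ of degree $m$ by $\hbar m+\epsilon\kappa$ whenever $f_\chi\neq0$.

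For $a$ of degree $0$ in the deformed algebra, put
$$T(a)=\sum_\chi f_\chi\sum_{m\geq0}\Tr(a\tau,\Delta(\chi)_m)\,t^m,$$
and extend $T$ by zero on the other graded components. For homogeneous $a$ and for $g=w\tau$, we have
\begin{equation}\label{eq:T}
T(aa')=t^{\deg a}\,T(a'\tau(a)),\qquad
T(\eu^mw)=(\hbar t\partial_t+\epsilon\kappa)^m\frac{f(g)}{\det(1-tg,V^*)}.
\end{equation}
If $x\in V^*$ satisfies $g(x)=\theta x$, the first identity gives
\begin{equation}\label{eq:rec}
(1-t\theta)\,T(xaw)=t\theta\,T([a,x]w).
\end{equation}
By induction on the multi-index $\beta$, it follows that $T(x^\alpha y^\beta w)$ belongs to $\CM(t)[\hbar,\epsilon]$ and is homogeneous of degree $|\beta|$ in $(\hbar,\epsilon)$.

\smallskip
\emph{Step 1: $T$ has no pole at $t=1$.} Let $\OC\subset\CM(t)$ be the local ring at $1$. By homogeneity we may set $\hbar=1$. Suppose that the claim fails, and let $l$ be minimal such that the coefficient of $\epsilon^l$ in some $T(a)$ is not in $\OC$. Taking this coefficient modulo $\OC$ defines a nonzero linear map $\bar T$ with values in $\CM(t)/\OC$. By minimality, $\bar T$ kills the multiples of $\epsilon$. So it is defined on the semidirect product of the Weyl algebra with $W$. It satisfies the first identity of \eqref{eq:T}, and \eqref{eq:rec}. Since $f$ is elliptic, the second identity gives $\bar T(\eu^mw)=0$.

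Fix $w$. Take for $(x_i)$ a basis of eigenvectors of $g=w\tau$, with eigenvalues $\theta_i$. The element $x_iy_i$ has degree $0$ and is fixed by $g$, so $\bar T([x_iy_i,a]w)=0$. Hence $\bar T(x^\alpha y^\beta w)=0$ for $\alpha\neq\beta$. Put $s_\alpha=\bar T(x^\alpha y^\alpha w)/\alpha!$, and write $\delta_i$ for the $i$-th unit multi-index. Then \eqref{eq:rec} reads
$$(1-t\theta_i)\,s_{\alpha+\delta_i}=t\theta_i\,s_\alpha .$$

We show that $s_\alpha=0$ by induction on $m=|\alpha|$. If $\alpha_i>0$ for some $i$ with $\theta_i\neq1$, this holds because $1-t\theta_i$ is a unit of $\OC$. If $\theta_i=\theta_j=1$, then
$$s_{\beta+\delta_i}=t^{-1}(1-t)\,s_{\beta+\delta_i+\delta_j}=s_{\beta+\delta_j}.$$
So the remaining $s_\alpha$ with $|\alpha|=m$ are all equal. They vanish, because the induction hypothesis gives $0=\bar T(\eu^mw)=m!\sum_{|\alpha|=m}s_\alpha$. Thus $\bar T=0$, a contradiction.

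\smallskip
\emph{Step 2: specialization.} Now set $\hbar=0$ and $\epsilon=1$, so that $T$ maps $\Hb$ to $\OC$. Let $T_\chi(a)\in\CM[t]$ be the graded trace of $a\tau$ on $\LC(\chi)$, for $\chi$ stable under $\tau$. Each Verma module involved in $T$ has a descending filtration, finite in each degree, whose factors are graded simple $\Hb\rtimes\la\tau\ra$-modules. The factors that are not simple over $\Hb$ contribute nothing to the trace of $a\tau$. Hence $T=\sum_\chi c_\chi(t)T_\chi$ with $c_\chi\in\CM[[t]]$.

By the density theorem, there are $a_{\chi'}\in\Hb$ such that the matrix $(T_\chi(a_{\chi'}))$ is the identity at $t=1$. This matrix is invertible over $\OC$, so $c_\chi\in\OC$. Multiply the equality $T(w)=\sum_\chi c_\chi T_\chi(w)$ by $\det(1-tw\tau,V^*)$ and put $t=1$. We get $f=\sum_\chi c_\chi(1)f_{\LC(\chi)}$.
\end{proof}

\section{Proof of Theorem B}\label{sec:lef}

\begin{proof}[Proof of Theorem~B(a)]
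Apply Theorem~\ref{theo:span} to $(V'',P,\tau)$ and write $f=\sum_\chi c_\chi f_{\LC(\chi)}$. Then $e_zf$ is the sum of the terms with $z_\chi=z$. So it is elliptic, and Proposition~\ref{prop:cusp} gives the second assertion.
\end{proof}

\hyp{For the rest of this section, $P$ is $\tau$-split and $f=e_zf$ is a nonzero elliptic function on $P\tau$. We fix an expression of $f$ as a combination of nonzero functions $f_{\LC(\chi)}$ with $z_\chi=z$.}

Put $f^N(g)=\sum_{n\in N}f(n^{-1}gn)$ for $g\in P\tau$. For $u\in\Zb$ and $b\in V'_\circ$, let $u_b\in\CM[V'^*]$ be the function $\xi\mapsto u(\psi(b,\xi))$.

\begin{theo}\label{theo:lef}
Let $b\in V'_\circ$.
\begin{itemize}
\item[(a)] The map $\xi\mapsto\Upsilon_-\psi(b,\xi)$ factors through a finite morphism $\pi_b:V'^*\to V'^*/N$ of degree $|N|$. If $u\in\CM[V'^*]^N$ is homogeneous, then $u\circ\pi_b-u$ has smaller degree than $u$.
\end{itemize}
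Put $\nu_b(h)=|N|^{-1}\sum_{\xi\in\pi_b^{-1}(0)}\deg_\xi(\pi_b)\,h(\xi)$, where $\deg_\xi$ is the local degree. There are linear maps $\Gamma_b=\Gamma_b^W:\CM[V'^*]\to\CF(W\tau)$ with the following properties.
\begin{itemize}
\item[(b)] $\Gamma_b(1)=\Ind_{P\tau}^{W\tau}f$, and $\Gamma_b(h)=0$ if $h$ vanishes on $\pi_b^{-1}(0)$.
\item[(c)] $\Gamma_b(u_bh)=\Omega(u)\Gamma_b(h)$ for all $u\in\Zb$ of degree $0$.
\item[(d)] $\Res_{P\tau}^{W\tau}\Gamma_b(h)=\nu_b(h)\,f^N$.
\item[(e)] Let $b_0,b_1\in V'$ and $M=W_{b_0}$, and assume that $b_1$ has stabilizer $P$ in $M$. Then $\Gamma^W_{b_1+tb_0}(h)$ tends to $\Ind_{M\tau}^{W\tau}\Gamma^M_{b_1}(h)$ as $t\to\infty$.
\end{itemize}
\end{theo}

\begin{proof}
By linearity we may assume that $f=f_\LC\neq0$, where $\LC=\LC(\chi)$ is a simple $\Hb(V'',P)$-module. Let $r=\dim V'$.

\smallskip
\emph{Step 1: a family of modules.} The space $\CM[V'^*]\otimes\LC$ is a module over $\Hb(V,P)=\CM[V'\times V'^*]\otimes\Hb(V'',P)$, with $\CM[V']$ acting by evaluation at $b$. Proposition~\ref{prop:be} turns it into an $\Hb\rtimes\la\tau\ra$-module
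$$X_b=\CM[V'^*]\otimes E,\qquad E=\CM W\otimes_{\CM P}\LC .$$
The group $W\rtimes\la\tau\ra$ acts on the second factor only, $\CM[V'^*]$ acts by endomorphisms, and $u\in\Zb$ acts as $u_b$. By \eqref{eq:be}, the element $D_y$ acts on the fiber at $\xi\in V'^*$ as $J_y(\xi)+B_y(b)$. Here $J_y(\xi)$ is the scalar $\la y,w\xi\ra$ on $w\otimes\LC$, and $B_y(b)\in\End(E)$ does not depend on $\xi$.

Let $\BC$ be the affine variety of $W\rtimes\la\tau\ra$-equivariant linear maps $B:V\to\End(E)$ such that the operators $J_y(\xi)+B_y$ commute for each $\xi$. It is stable under multiplication by scalars. Each $B\in\BC$ makes $\CM[V'^*]\otimes E$ into a coherent sheaf $X_B$ on $V'^*\times V^*$. Its support consists of the pairs $(\xi,\mu)$ such that $\mu$ is a joint eigenvalue of the $J_y(\xi)+B_y$. Fix invariant Hermitian norms. By looking at the largest component of an eigenvector in the decomposition $E=\bigoplus w\otimes\LC$, we find a constant $C$ such that every point of the support satisfies
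\begin{equation}\label{eq:est}
|\mu-w\xi|\leq C\|B\|\quad\text{for some }w\in W.
\end{equation}
So the support of the whole family is proper, hence finite, over $\BC\times V^*$.

\smallskip
\emph{Step 2: traces.} For $g\in W\tau$, $\mu\in(V^*)^g$ and $h\in\CM[V'^*]$, put
$$\Gamma_B(h;g,\mu)=\sum_i(-1)^{r+i}\Tr\bigl(hg,\Ext^i_{\CM[V^*]}(\CM_\mu,X_B)\bigr).$$
As $(B,\mu)$ varies, the Koszul complexes computing these groups form a bounded complex of free modules over $\CM[\BC\times(V^*)^g]$. Its cohomology is finitely generated by Step~1, so it is a perfect complex. Hence $\Gamma_B(h;g,\mu)$ is a regular function of $(B,\mu)$. We define $\Gamma_b(h)(g)=\Gamma_{B(b)}(h;g,0)$.

Property (c) follows from \eqref{eq:central}. For $h=1$ the trace is an algebraic integer, so it is constant along the line $\CM B(b)$. The sheaf $X_0$ is induced from the sheaf $\OC_{V'^*}\otimes\LC$ on $V^*$, whose signed Koszul character on $P\tau$ is $\det(1-g,V''^*)\Tr(g,\LC)=f(g)$. This proves the first half of (b). If $h$ vanishes at each $\xi$ with $\Upsilon_-\psi(b,\xi)=0$, then it acts nilpotently on $K^\bullet(X_b)$. This gives the second half, once (a) is known.

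For (e), apply \eqref{eq:be} to the subgroup $P$. The terms with $H\in\AC_M$ do not depend on $t$, and the others tend to $0$. So $B(b_1+tb_0)$ converges in $\BC$, and the limit sheaf is induced from the sheaf $X_{b_1}$ attached to $M$. Now (e) follows by continuity.

\smallskip
\emph{Step 3: far from the walls.} Fix $B=B(b)$. Call $\xi\in V'^*$ \emph{far} if $|\xi-w\xi|$ is large compared with $C\|B\|$ for all $w\notin P$. For such a $\xi$, the balls of radius $C\|B\|$ around the points $w\xi$, $w\in W/P$, are disjoint. Let $E_\xi\subset E$ be the sum of the generalized eigenspaces whose eigenvalues lie in the ball around $\xi$. Deforming $B$ to $0$ along a segment shows that $E_\xi\simeq\LC$ as a module over $P\rtimes\la\tau\ra$.

Since $f\neq0$, some $g\in P\tau$ with $V^g=V'$ has nonzero trace on $E_\xi$. So $g$ fixes one of the eigenvalues on $E_\xi$, which is therefore a point $\mu(\xi)$ of $V'^*$. All eigenvalues on $E$ are $W$-conjugate, since $\CM[D]^W\subset\Zb$ acts by scalars. Moreover $w\mu(\xi)$ is in the ball around $\xi$ only if $w\in P$. So $\mu(\xi)$ is the only eigenvalue on $E_\xi$. It is holomorphic in $\xi$, and $\mu(\xi)-\xi$ is bounded. By Cauchy's estimates and the contraction principle, the equation $\mu(\xi)=\mu$ has a unique solution $\xi=\xi(\mu)$ when $\mu$ is sufficiently far, and $\xi\mapsto\mu(\xi)$ is a local isomorphism there.

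For far $\xi$, the point $\Upsilon_-\psi(b,\xi)$ is the class of $\mu(\xi)$. Far points are Zariski dense, so $\xi\mapsto\Upsilon_-\psi(b,\xi)$ dominates the image of $V'^*$ and lifts to its normalization $V'^*/N$. The lift $\pi_b$ is finite by \eqref{eq:est}. By \eqref{eq:est} and Lemma~\ref{lem:fibers}, its fiber over a sufficiently far $\mu$ consists of the $|N|$ points $\xi(n^{-1}\mu)$, $n\in N$. The last assertion of (a) holds because $\mu(\xi)-\xi$ is bounded.

\smallskip
\emph{Step 4: proof of} (d). Let $g\in P\tau$ and let $\mu\in V'^*$ be sufficiently far. Near $(\xi(\mu),\mu)$, the sheaf $X_B$ is supported on the graph of $\xi\mapsto\mu(\xi)$. This graph is fixed pointwise by $g$ and projects isomorphically onto an open subset of $V'^*\subset V^*$. Filter $X_B$ by the powers of the ideal of the graph. For general $\mu$ the factors are locally free on the graph, and their fibers add up to $\LC$ as a module over $P\rtimes\la\tau\ra$. So this point contributes $h(\xi(\mu))f(g)$ to $\Gamma_B(h;g,\mu)$. Transporting by representatives of $N$, we obtain
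$$\Gamma_B(h;g,\mu)=\sum_{n\in N}h\bigl(\xi(n^{-1}\mu)\bigr)\,f(n^{-1}gn).$$
Summing over the $N$-orbit of $\mu$ gives
$$\sum_{n\in N}\Gamma_B(h;g,n\mu)=\Tr_{\pi_b}(h)(\mu)\,f^N(g),$$
where $\Tr_{\pi_b}(h)\in\CM[V'^*]^N$ is the trace of $h$ along $\pi_b$. Both sides are polynomials in $\mu\in V'^*$, so the equality holds at $\mu=0$. This is (d).
\end{proof}

In particular $\Res\Ind f=f^N$, and for $u\in\Zb$ of degree $0$ we have
\begin{equation}\label{eq:lef}
\Res_{P\tau}^{W\tau}\bigl(\Omega(u)\Ind_{P\tau}^{W\tau}f\bigr)=\nu_b(u_b)\,f^N .
\end{equation}

\begin{proof}[Proof of Theorem~B(b)]
Let $\overline\SC$ be the closure of $\SC_{P,z}$. It is stable under $\CM^\times$. If $p\notin\overline\SC$, then $u^p$ vanishes on $\overline\SC\cap\Upsilon_-^{-1}(0)$, so $e_p\Ind f=\Gamma_b(u^p_b)=0$.

Assume that $p\in\overline\SC$, and let $Y$ be the normalization of $\overline\SC$. The map $\Upsilon$ lifts to a finite surjection $Y\to V'/N\times V'^*/N$, which is open because its target is normal. By \eqref{eq:est}, the map $(b,\xi)\mapsto(Nb,\pi_b(\xi))$ is proper over $V'_\circ/N\times V'^*/N$. So every point of $Y$ above this open set comes from a pair $(b,\xi)$. Hence there are points $\psi(b,\xi)$ with $\pi_b(\xi)=0$ that are arbitrarily close to $p$. The function $u^p$ is equal to $1$ at such a point, so $\nu_b(u^p_b)>0$ for some $b$. Also $f^N=\Res\Ind f\neq0$ by Frobenius reciprocity. Now \eqref{eq:lef} gives $e_p\Ind f\neq0$.
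\end{proof}

\section{Gaudin elements and parabolic induction}\label{sec:gaudin}

In this section $\tau=1$. We give $\CF(W)$ the symmetric bilinear form for which $\Irr(W)$ is an orthonormal basis.

Let $b\in V_\reg$. The fiber at $b$ of the free $\CM[V]$-module $\Delta(E)$ is $E$. Since $D_y$ kills $1\otimes E$, the function $y\in\CM[V^*]$ acts on this fiber as the \emph{Gaudin element}
$$G_y(b)=\sum_{H\in\AC}\frac{\la y,\alpha_H\ra}{\la b,\alpha_H\ra}\,\eta_H\in\CM W .$$
So $y\mapsto G_y(b)$ extends to a morphism of algebras $h\mapsto h(G(b))$ from $\CM[V^*]$ to $\CM W$. Put
$$\gamma_b(h)=\sum_{\chi\in\Irr(W)}\chi\bigl(h(G(b))\bigr)\,\chi,$$
and let $\CC(W)$ be the span of all the $\gamma_b(h)$. The commutative algebra generated by the $G_y(b)$ is spanned by idempotents and nilpotent elements, so $\CC(W)$ is spanned by characters. (For general $b$ these are the cellular characters of \cite{BR}.) In particular the form is non-degenerate on $\CC(W)$.

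We use the notation $u_b$, $\pi_b$, $\nu_b$ of Section~\ref{sec:lef} for $P=1$.

\begin{lem}\label{lem:gaudin}
\leavevmode
\begin{itemize}
\item[(a)] $\gamma_b(u_bh)=\Omega(u)\gamma_b(h)$ for $u\in\Zb$ of degree $0$. In particular $\CC(W)$ is stable under $\eta_W$, and it contains $\sum_{z_\chi=p}\chi(1)\chi$ for each $p$.
\item[(b)] The value of $\gamma_b(h)$ at $1$ is $|W|\,\nu_b(h)$.
\item[(c)] If $M=W_{b_0}$ and $b_1$ is regular for $M$, then $\gamma_{b_1+tb_0}(h)$ tends to $\Ind_M^W\gamma_{b_1}^M(h)$ as $t\to\infty$.
\end{itemize}
\end{lem}

\begin{proof}
Assertion (a) holds because $u$ acts on $\Delta(\chi)$ by $u(z_\chi)$. For (b), let $\CM[D]^{\mathrm{co}}$ be the coinvariant algebra. The fiber at $b$ of $\Hb\otimes_{\CM[D]\rtimes W}\CM[D]^{\mathrm{co}}$ is the ring of the scheme $\pi_b^{-1}(0)$. This module is filtered by Verma modules with sum $\Delta(\CM W)$. Comparing the traces of $h$ gives (b). Finally $G_y(b_1+tb_0)$ tends to $G_y^M(b_1)$, which gives (c).
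\end{proof}

\begin{prop}\label{prop:tower}
If $W\neq1$, then
$$\CC(W)=\sum_{M}\CM[\eta_W]\Ind_M^W\CC(M),$$
where $M$ runs over the proper parabolic subgroups.
\end{prop}

\begin{proof}
We may assume that $V^W=0$. The inclusion $\supset$ follows from Lemma~\ref{lem:gaudin}.

\smallskip
\emph{Step 1: $\Res^W_M\CC(W)\subset\CC(M)$.} For $f\in\CF(W)$, consider the virtual $\Zb$-module $\Delta(f)^W$, which is free over $\CM[V]^W$. The trace of $u\in\Zb$ on it takes the value $\la f,\gamma_b(u_b)\ra$ at $b$, and every polynomial on $V^*$ is of the form $u_b$. So $f\perp\CC(W)$ if and only if all these traces vanish. Equivalently, the cycle of dimension $\dim V$ defined by $\Delta(f)^W$ on $\ZC$ is zero.

Now let $f\in\CF(M)$ be orthogonal to $\CC(M)$. For $\mu\in(V^*)^M$ and an $M$-module $E$, put $\Delta_\mu(E)=\Hb\otimes_{\CM[D]\rtimes M}(\CM_\mu\otimes E)$. If $W_\mu=M$, the dual form of Proposition~\ref{prop:be} identifies $\Delta_\mu(E)^W$ with the translate by $\mu$ of the $M$-invariants in the Verma module of $E$ over $\Hb(V,M)$. So the cycle of $\Delta_\mu(f)^W$ is zero, and the trace of each $u\in\Zb$ on it vanishes. This trace is polynomial in $\mu$, and $\Delta_0(f)=\Delta(\Ind f)$. Hence $\Ind f\perp\CC(W)$. The claim follows by Frobenius reciprocity.

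\smallskip
\emph{Step 2: $f_\LC\perp\CC(W)$ for $\LC=\LC(\chi)$.} Consider graded $\Hb$-modules that are finitely generated over $\CM[V]$. Such a module $X$ is a quotient of $\Hb\otimes_{\CM[D]\rtimes W}X_{\leq m}$ for large $m$, and the latter is free over $\CM[V]$. By the syzygy theorem, $\LC$ has a finite resolution by modules free over $\CM[V]$. Each of these is filtered by Verma modules, since its component of lowest degree generates a Verma submodule with free quotient (as in \cite{GGOR}).

Let $\sum_{\chi'}n_{\chi'}\Delta(\chi')$ be the alternating sum of all the factors, the grading being forgotten. Comparing graded characters of $W$ gives $\sum n_{\chi'}\chi'=f_\LC$. The module $\LC$ is supported at $0\in V$, so the fibers of the resolution at $b$ form an exact complex. Taking the trace of $h$ gives $\la f_\LC,\gamma_b(h)\ra=0$.

\smallskip
\emph{Step 3.} The orthogonal complement in $\CC(W)$ of the right-hand side is stable under the semisimple operator $\eta_W$. Let $f$ be an element of one of the eigenspaces of $\eta_W$ on it. For each proper parabolic subgroup $M$, the function $\Res_M^Wf$ lies in $\CC(M)$ by Step~1 and is orthogonal to $\CC(M)$, so it is zero. Thus $f$ is elliptic. By Theorem~\ref{theo:span} and Step~2 we have $f\perp\CC(W)$, so $f=0$.
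\end{proof}

\section{Proof of Theorem A}\label{sec:A}

\hyp{We now return to the setting of \S\ref{sub:unip}. We write $\ZC'=\ZC_{k_\lambda}(V',W')$, and a prime marks the objects attached to $(V',W',k_\lambda)$.}

\subsection{Deligne--Lusztig multiplicities}
For $g\in W\varphi$, let $\Tb_g$ be an $F$-stable maximal torus of type $g$. For a linear combination $\rho$ of unipotent characters of $\Gb^F$, define $f_\rho\in\CF(W\tau)$ by
$$f_\rho(\zeta g)=\la\rho,R_{\Tb_g}^\Gb1\ra .$$
We use the same notation for Levi subgroups. The following facts are standard; see \cite[Chapters~4 and~5]{Lu}, \cite[\S4]{BrMi} and \cite{GeMa}.

\begin{itemize}
\item[(U1)] The map $\rho\mapsto f_\rho$ transforms $R_\Mb^\Gb$ and ${}^*R_\Mb^\Gb$ into $\Ind_{M\tau}^{W\tau}$ and $\Res_{M\tau}^{W\tau}$. This follows from transitivity and from the Mackey formula with a torus.
\item[(U2)] If $\rho(1)\neq0$, then $f_\rho\neq0$, because the regular character is uniform.
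\item[(U3)] If $\rho$ is irreducible, then $f_\rho$ is a combination of the $\tilde\chi$ with $\chi$ in the Lusztig family attached to $\rho$. The sum of the reflections acts on all these $\chi$ by the scalar $\kappa(\rho)$.
\end{itemize}

The idea of testing the truncated Fourier transform on towers of parabolic subgroups, used in the next proof, is due to Michel \cite{Mi}, following Chapuy and Douvropoulos \cite{CD}.

\begin{prop}\label{prop:fam}
For a Weyl group with equal parameters, $z_\chi$ depends only on the Lusztig family of $\chi$.
\end{prop}

\begin{proof}
We may take $\Gb$ split and $\tau=1$. Let $\rho_\chi$ be the principal series character attached to $\chi\in\Irr(W)$, and let $\Phi$ be the endomorphism $\chi\mapsto f_{\rho_\chi}$ of $\CF(W)$. It commutes with parabolic induction by \cite{HL} and (U1). It commutes with $\eta_W$ by (U3), because $\rho_\chi$ belongs to the family of $\chi$. By Proposition~\ref{prop:tower} and induction on the rank, $\Phi$ is the identity on $\CC(W)$. In particular it fixes $\gamma=\sum_{z_\chi=p}\chi(1)\chi$.

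Let $\chi_0$ be the special character of a Lusztig family. By \cite[Theorem~4.23]{Lu}, the number $\la\Phi(\chi),\chi_0\ra$ is positive if $\chi$ is in this family, and is zero otherwise. If the family contains some $\chi$ with $z_\chi=p$, then $\la\gamma,\chi_0\ra=\la\Phi(\gamma),\chi_0\ra>0$. So $z_{\chi_0}=p$.
\end{proof}

Thus $f_\rho=e_{z_\rho}f_\rho$ and $\eu(z_\rho)=\kappa(\rho)$ for each unipotent character $\rho$.

\begin{proof}[Proof of Theorem~A(a)]
Let $g\in P\varphi$ be such that $\zeta g$ has a nonzero fixed vector in $V''$. The centralizer in $\Lb$ of the Sylow $\Phi_d$-subtorus of $\Tb_g$ is then a proper $d$-split Levi subgroup containing $\Tb_g$. As $\lambda$ is $d$-cuspidal, $f_\lambda(\zeta g)=0$. So $f_\lambda$ is elliptic. It is nonzero by (U2), and Theorem~B(a) shows that $z_\lambda$ is $\tau$-cuspidal.

Clearly $W'$ fixes $z_\lambda$. Conversely, let $n\in N$ fix $z_\lambda$. We compare $\lambda$ and ${}^n\lambda$ on the factors of the adjoint group of $\Lb$. In types $A$ and $D$, the fibers of $\chi\mapsto z_\chi$ are the Lusztig families \cite{GoMa,Be2,BT}. On the product of the factors of type $A$ each family has one element, so $\lambda$ and ${}^n\lambda$ agree there.

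Each irreducible component of $W$ contains at most one component of $P$ of another type. So $n$ stabilizes each remaining factor, and acts on it by an automorphism of algebraic groups. By a theorem of Lusztig \cite[Theorem~2.5]{Mal}, such an automorphism fixes every unipotent character, except for some characters in type $D$ which are alone in their families. In that case $n$ fixes the family, so it fixes the character. Hence ${}^n\lambda=\lambda$.
\end{proof}

From now on we apply Section~\ref{sec:lef} with $f=f_\lambda$ and $z=z_\lambda$. By (U2), $f^N\neq0$. For $\rho\in\Un(\Gb,\lambda)$ put $n_\rho=\la R_\Lb^\Gb\lambda,\rho\ra$. By Theorem~\ref{theo:bmm}, Lusztig induction from a $d$-split Levi subgroup respects the series. So all constituents of ${}^*R_\Lb^\Gb\rho$ are $N$-conjugate to $\lambda$, and ${}^*R_\Lb^\Gb\rho=n_\rho\sum_{n\in N/W'}{}^n\lambda$. By (U1),
\begin{equation}\label{eq:res}
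\Ind_{P\tau}^{W\tau}f=\sum_{\rho}n_\rho f_\rho,\qquad \Res_{P\tau}^{W\tau}f_\rho=\frac{n_\rho}{|W'|}\,f^N .
\end{equation}
Comparing with \eqref{eq:lef}, we obtain for every $u\in\Zb$ of degree $0$ and every $b\in V'_\circ$ the identity
\begin{equation}\label{eq:key}
\nu_b(u_b)=\frac1{|W'|}\sum_{\rho\in\Un(\Gb,\lambda)}n_\rho^2\,u(z_\rho).
\end{equation}

\subsection{The closure of the leaf}
The variety $(V'_\circ\times V'^*)/W'$ is a dense open subset of $\ZC'$. By Theorem~A(a) and Lemma~\ref{lem:fibers}, the map \eqref{eq:psi} defines a birational map $\psi$ from $\ZC'$ to the closure of $\SC_{P,z}$. We must show that it is a finite morphism.

\begin{lem}\label{lem:rank1}
Assume that $\AC'=\{H\}$, that is, $\Gb=\Mb_H$. Then the coefficients in \eqref{eq:param} have sum zero, and $\psi$ extends to a morphism $\ZC'\to\ZC$.
\end{lem}

\begin{proof}
The factors $V^W\times(V^*)^W$ of $\ZC$ and $H\times H^*$ of $\ZC'$ split off, so we may assume that $\dim V'=1$. We regard $b$ and $\xi$ as dual coordinates. The groups $W'\subset N$ are cyclic, and we put $m=|W'|$. By Theorem~\ref{theo:bmm}, the series consists of $m$ characters $\rho_j$, with $n_{\rho_j}=\pm1$. Put $\kappa_j=\kappa(\rho_j)-\kappa(\lambda)$.

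Choose $g\in P\tau$ with $f^N(g)\neq0$, so that $V^g=V'$. Let $s\notin P$ be a reflection. If $sgv=v$, then $(g-1)v=(s-1)v$ belongs both to $V''$ and to the root line of $s$. These meet in $0$, so $v\in V'\cap V^s=0$. Thus $sg$ is not conjugate into $P\tau$, and $(\Ind f)(sg)=0$. It follows that
$$(\eta_W\Ind f)(g)=(\eta_Pf^N)(g)=\kappa(\lambda)f^N(g).$$
By \eqref{eq:res}, this says that $\sum_j\kappa_j=0$.

Apply \eqref{eq:key} to $u=(\eu-\kappa(\lambda))^i$, for which $u_b=(b\xi)^i$. We get $\nu_b((b\xi)^i)=m^{-1}\sum_j\kappa_j^i$ for all $i\geq0$. By Theorem~\ref{theo:lef}(a), in the coordinate $\mu^{|N|}$ of $V'^*/N$ the map $\pi_b$ is a monic polynomial of degree $|N|$. We have just computed the power sums of its roots, so
$$\pi_b(\xi)=\Bigl(b^{-m}\prod_j(b\xi-\kappa_j)\Bigr)^{|N|/m}.$$

The Dunkl element of $\Hb'$ is $D'=b^{-1}(b\xi-\eta'_H)$. Conjugation by $b$ permutes the primitive idempotents of $\CM W'$ cyclically, so $D'^m=b^{-m}\prod_j(b\xi-\kappa_j)$. Hence $\psi^*\Pb\subset\CM[b^m,D'^m]\subset\Zb'$. Since $\Zb$ is integral over $\Pb$ and $\Zb'$ is normal, $\psi^*\Zb\subset\Zb'$.
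\end{proof}

\begin{proof}[Proof of Theorem~A(b)]
Let $b_0$ be a point of $H\in\AC'$ that lies on no other member of $\AC'$. Its stabilizers in $W$ and $W'$ are $M_H$ and $W'_H$. Lemma~\ref{lem:rank1}, applied to $\Mb_H$, gives a morphism $\psi_H:\ZC(V',W'_H)\to\ZC(V,M_H)$. All the charts of Proposition~\ref{prop:be} are generically the identity, so
$$\psi\circ j_{W'_H}=j_{M_H}\circ\psi_H$$
as rational maps. The right-hand side is defined above $b_0$, and $j_{W'_H}$ is \'etale and bijective on the fibers above $b_0$. So $\psi$ is defined at all points of $\ZC'$ above $b_0$. As $\Upsilon'_+$ is flat, $\psi$ is defined outside a subset of codimension at least $2$. Since $\ZC'$ is normal and $\ZC$ is affine, $\psi$ is a morphism. It is equivariant and Poisson because it is so generically.

Let $u\in\CM[V^*]^W$ be homogeneous of degree $i$, with restriction $u'$ to $V'^*$. By Theorem~\ref{theo:lef}(a), the element $\psi^*(u(D))-u'(D')$ of $\Hb'$ has order less than $i$ in $\xi$. It has degree $-i$ for the grading, so it is zero by the PBW decomposition. Therefore
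\begin{equation}\label{eq:ups}
\Upsilon\circ\psi=\mathrm{pr}\circ\Upsilon',
\end{equation}
where $\mathrm{pr}:V'/W'\times V'^*/W'\to V/W\times V^*/W$ is the natural finite map. So $\psi$ is finite. It is birational onto the closure of the leaf and its source is normal, so it is the normalization.
\end{proof}

\subsection{Fixed points}
By \eqref{eq:ups}, the map $\pi_b$ is the composite of $\pi'_b$ with $V'^*/W'\to V'^*/N$. Hence $\nu_b=\nu'_b$. For $p\in\ZC^{\CM^\times}$ put $e'_p=\Omega'(\psi^*u^p)=\sum_{\psi(z_\phi)=p}e_\phi$. Theorem~\ref{theo:lef}(c),(d) and Lemma~\ref{lem:gaudin}(a),(b) give
\begin{equation}\label{eq:pair}
\Res_{P\tau}^{W\tau}\bigl(e_p\Gamma_b(h)\bigr)=\frac{\bigl(e'_p\gamma'_b(h)\bigr)(1)}{|W'|}\,f^N
\end{equation}
for all $b\in V'_\circ$ and $h\in\CM[V'^*]$.

\begin{proof}[Proof of Theorem~A(c)]
Take $h=1$ in \eqref{eq:pair} and use \eqref{eq:res}. The last assertion follows because every fixed point in the image of the finite map $\psi$ is of the form $\psi(z_\phi)$.
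\end{proof}

\begin{proof}[Proof of Theorem~A(d)]
Let $\mathsf{K}$ be the linear operator that multiplies each unipotent character $\rho$ of each $\Mb^F$ by $\kappa(\rho)-\kappa(\lambda)$. So $f_{\mathsf{K}\rho}=(\eta_M-\kappa(\lambda))f_\rho$. Write $\eta'_M$ for the sum of the $\eta'_H$ with $M_H\subset M$. We first show that
\begin{equation}\label{eq:euler}
\mathsf{K}\circ I_\Mb=I_\Mb\circ\eta'_M .
\end{equation}

By transitivity it is enough to treat $\Mb=\Gb$. Every reflection outside $P$ lies in exactly one $M_H$, so $\eta_W-\eta_P=\sum_{H\in\AC'}(\eta_{M_H}-\eta_P)$. Let $\rho=I_\Gb(\phi)$ with $\phi\in\Irr(W')$. We apply this identity to $f_\rho$ and evaluate on $P\tau$, where $\eta_P$ acts by $\kappa(\lambda)$ in view of \eqref{eq:res}. We find that
$${}^*R_\Lb^\Gb\,\mathsf{K}\rho\qquad\text{and}\qquad\sum_{H\in\AC'}{}^*R_\Lb^{\Mb_H}\,\mathsf{K}\,{}^*R_{\Mb_H}^\Gb\rho$$
define the same function on $P\tau$. Both are combinations of $N$-conjugates of $\lambda$. The functions attached to these conjugates are linearly independent, because they belong to distinct fixed points by Theorem~A(a). So the coefficients of $\lambda$ agree. By transitivity and \eqref{eq:param}, this reads
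$$\bigl(\kappa(\rho_\phi)-\kappa(\lambda)\bigr)\,\phi(1)=\sum_{H\in\AC'}\phi(\eta'_H),$$
which is \eqref{eq:euler}.

For each $M$, let $\VC_M\subset\CF(M\tau)\oplus\CF(W'_M)$ be the span of the pairs $(\Gamma_b^M(h),\gamma_b^{W'_M}(h))$, where $h\in\CM[V'^*]$ and $b\in V'$ has stabilizer $P$ in $M$. Multiplying $h$ by $\la b,\xi\ra$ shows that $\VC_M$ is stable under $(\eta_M-\kappa(\lambda),\eta'_M)$. By Theorem~\ref{theo:lef}(e) and Lemma~\ref{lem:gaudin}(c), induction maps $\VC_M$ into $\VC_{M'}$ for $M\subset M'$. We claim that
$$(f_{I_\Mb(\gamma)},\gamma)\in\VC_M\quad\text{for all }\gamma\in\CC(W'_M).\leqno{(\bigstar)}$$
If $W'_M=1$, take $h=1$. Otherwise, every proper parabolic subgroup of $W'_M$ is $W'_{M_1}$ for some $\tau$-split $M_1$ with $P\subset M_1\subsetneq M$. So $(\bigstar)$ follows by induction on $M$ from Proposition~\ref{prop:tower}, transitivity and \eqref{eq:euler}.

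Now fix two distinct points $p,p_1\in\ZC^{\CM^\times}$. The character $\gamma=\sum_{\psi(z_\phi)=p_1}\phi(1)\phi$ belongs to $\CC(W')$, and $e'_p\gamma=0$. By $(\bigstar)$ and \eqref{eq:pair}, the restriction of $e_pf_{I_\Gb(\gamma)}$ to $P\tau$ is zero. By \eqref{eq:res}, this restriction is $|W'|^{-1}f^N$ times the sum of the $\phi(1)^2$ over all $\phi$ with $\psi(z_\phi)=p_1$ and $z_{\rho_\phi}=p$. So there is no such $\phi$, and $\psi(z_\phi)=z_{\rho_\phi}$ for every $\phi$.
\end{proof}

\end{document}
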